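# The Gumbel law for the spectral radius of real and complex random matrices with a variance profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n\times n$ matrix with independent centered entries and a flat variance matrix $S$. Alt, Erdős and Krüger proved that its spectral radius is $\sqrt{\varrho(S)}+O(n^{-1/2+\varepsilon})$. We determine the correction and its limit law. The outermost eigenvalues converge to a Poisson process, and both the spectral radius and the largest real part have Gumbel fluctuations. The profile enters only through $\varrho(S)$ and an effective dimension given by the Perron vectors of $S$. For real entries the result is new even in the i.i.d. case.

## 1. Results

Write $\varrho(\cdot)$ for the spectral radius. Let $X=(x_{ij})$ have independent centered entries, and put $S_{ij}=\mathbb E|x_{ij}|^2$. We assume the following, with positive constants independent of $n$.

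* **(A1)** $s_*/n\le S_{ij}\le s^*/n$.
* **(A2)** $\mathbb E|\sqrt n\,x_{ij}|^p\le C_p$ for every $p$.
* **(B)** Either all entries are real ($\beta=1$, $\mathbb F=\mathbb R$), or $|\mathbb Ex_{ij}^2|\le(1-c_*)S_{ij}$ for all $i,j$ ($\beta=2$, $\mathbb F=\mathbb C$).

The entries need not have densities, and the profile need not converge.

### Previous results

Under (A1), (A2) and a mild regularity condition, Alt, Erdős and Krüger [1] proved that $|\varrho(X)-\sqrt{\varrho(S)}|\le n^{-1/2+\varepsilon}$ with very high probability. Hachem and Louvaris [9] and Han [10] gave bounds for more general profiles and tails. These works identify neither the leading correction nor a limit law.

For the complex and real Ginibre ensembles, the Gumbel law is due to Rider [13] and Rider and Sinclair [14]. For the rightmost eigenvalue see [5] and the references there. Cipolloni, Erdős and Xu obtained three-term asymptotics [6], and then the Gumbel and Poisson limits [7], for complex i.i.d. entries with $\mathbb Ex_{ij}^2=0$. The real case is left to future work in [7]. To my knowledge, no limit law was known for a general variance profile or for real non-Gaussian entries.

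### New results

Let $\mathbf l,\mathbf r$ be positive left and right Perron vectors of $S$. Define the *effective dimension*
$$N=\frac{\big(\sum_i\mathbf l_i\mathbf r_i\big)^2}{\sum_i\mathbf l_i^2\mathbf r_i^2}.$$
By (A1), the entries of each Perron vector are comparable, so $cn\le N\le n$. Put
$$\gamma=\log\frac N{2\pi}-2\log\log N,\qquad \gamma'=\frac12\Big(\log\frac{N}{2\pi^4}-5\log\log N\Big).$$

**Theorem 1.** Assume (A1), (A2) and (B). Let $\lambda_j$ be the eigenvalues of $X/\sqrt{\varrho(S)}$, and let $x\in\mathbb R$. As $n\to\infty$:

**(a)** The spectral radius satisfies
$$\mathbb P\left(\frac{\varrho(X)}{\sqrt{\varrho(S)}}\le1+\sqrt{\frac{\gamma}{4N}}+\frac{x}{\sqrt{4N\gamma}}\right)\to\exp\Big(-\frac\beta2e^{-x}\Big).$$

**(b)** The points $\big(\sqrt{4N\gamma}\,(|\lambda_j|-1)-\gamma,\ \arg\lambda_j\big)$ converge, on every set $\{x\ge x_0\}$, to a Poisson process of intensity $e^{-x}dx\,d\theta/2\pi$. For $\beta=2$ the angle ranges over the circle. For $\beta=1$ we keep the eigenvalues with $\operatorname{Im}\lambda_j\ge0$, and $\theta\in[0,\pi]$.

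**(c)** The largest real part satisfies
$$\mathbb P\left(\max_j\operatorname{Re}\lambda_j\le1+\sqrt{\frac{\gamma'}{4N}}+\frac{x}{\sqrt{4N\gamma'}}\right)\to\exp\Big(-\frac\beta2e^{-x}\Big).$$

For matrices of independent signs, $N=n$. For $S_{ij}=d_i/n$, $N=(\sum d_i)^2/\sum d_i^2$. Some hypothesis like (B) is needed, because the real and complex limits differ. Complex entries with degenerating covariance are not treated here.

From now on we normalize $\varrho(S)=1$. Set $\delta=10^{-3}$, $\ell=n^{-1/2}/\log n$, $u=u(z)=|z|^2-1$, and
$$\mathcal W=\Big\{z:\ \tfrac12\sqrt{\tfrac{\log N}N}\le u\le n^{-1/2+\delta}\Big\},\qquad \psi(z)=\frac1{\pi u}\sqrt{\frac N{2\pi}}\,e^{-Nu^2/2}.$$
Let $\mu$ be the measure $\psi(z)\,d^2z$ on $\mathcal W$. Let $\mathcal N_X(\Omega)$ be the number of eigenvalues of $X$ in $\Omega$. Theorem 1 follows from the next result.

**Theorem 2.** Let $\Omega_1,\dots,\Omega_L$ be disjoint $n$-dependent Borel sets whose open $\ell$-neighborhoods lie in $\mathcal W$. If $\beta=1$, assume they are invariant under conjugation. Put $\mathcal C=\bigcup_j\partial\Omega_j$, and let $\mathcal C^\ell$ be its open $\ell$-neighborhood. Suppose $\mu(\Omega_j)\to\mu_j<\infty$ and $\mu(\mathcal C^\ell)\to0$. Then the variables $\frac\beta2\mathcal N_X(\Omega_j)$ converge jointly to independent Poisson variables with means $\frac\beta2\mu_j$.

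### Method

In Sections 3–5 we treat Gaussian entries by splitting off a Ginibre component. We use partial Schur decomposition [8] and a duality formula for determinants, as in work on deformed Ginibre matrices [11, 12].

In Section 6 we show that, in the Gaussian model, a small pseudospectrum avoids $\mathcal C$. Eigenvalue counts are locally constant on this event. We can therefore pass to general entries by a Lindeberg replacement [3] in which only a smooth cutoff is differentiated (Section 7). That two moments suffice at the edge was observed in [4], and a cutoff on the least singular value appears in [7]. Unlike those papers, we do not use Girko's formula.

## 2. Notation and quoted results

"W.v.h.p." means with probability at least $1-n^{-D}$, for every $D$ and all large $n$. We write $\xi\prec\zeta$ if $|\xi|\le n^\varepsilon\zeta$ w.v.h.p. for every $\varepsilon>0$. Operations on vectors are entrywise, and $\langle v\rangle$ is the average of the entries of $v$. Singular values are ordered as $\sigma_1\le\sigma_2\le\cdots$. The letter $\Xi$ denotes a matrix of the appropriate size with independent standard $\mathbb F$-Gaussian entries.

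Define
$$G=G^z(\eta)=\begin{pmatrix}-i\eta&X-z\\(X-z)^*&-i\eta\end{pmatrix}^{-1},\qquad f_z(\eta)=\frac\eta2\operatorname{Im}\operatorname{Tr}G=\sum_j\frac{\eta^2}{\sigma_j(X-z)^2+\eta^2}.$$
Let $v_1,v_2$ be the positive vectors solving
$$\frac1{v_1}=\eta+Sv_2+\frac{|z|^2}{\eta+S^Tv_1},\qquad\frac1{v_2}=\eta+S^Tv_1+\frac{|z|^2}{\eta+Sv_2}.\tag{1}$$
We quote three results. The first two are uniform over matrices that satisfy (A1) and (A2) with given constants and have $\varrho(S)=1$.

**(I1)** [1, Lemma 3.3 and Theorem 5.2]. There is $\tau_*>0$ with the following property. Let $1\le|z|\le1+\tau_*$ and $n^\varepsilon\max(n^{-3/4},u^{1/6}n^{-2/3})\le\eta\le1$, with $\varepsilon>0$ fixed. Then $v_1\asymp v_2\asymp\rho:=\eta/(u+\eta^{2/3})$, and
$$|G_{ab}-M_{ab}|\prec\sqrt{\frac\rho{n\eta}}+\frac1{n\eta},\qquad\frac1n|\operatorname{Tr}(G-M)|\prec\frac1{n\eta}.$$
Here $M$ has diagonal blocks $i\operatorname{diag}v_1$ and $i\operatorname{diag}v_2$, and its off-diagonal blocks are bounded diagonal matrices.

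**(I2)** [1, Remark 2.2]. For every $\varepsilon>0$, $\varrho(X)\le1+n^{-1/2+\varepsilon}$ w.v.h.p.

**(I3)** [2, Theorem 2.1], applied to the Hermitization. Let $A=\sum_\nu g_\nu A_\nu$, with independent standard real Gaussians $g_\nu$, have independent entries of variance $O(1/n)$. Let $A_{\rm free}=\sum_\nu A_\nu\otimes\mathsf s_\nu$, where $(\mathsf s_\nu)$ is a free semicircular family. For each $z$, w.v.h.p. $\sigma_1(A-z)\ge\|(A_{\rm free}-z)^{-1}\|^{-1}-n^{-1/5}$.

We use the three scales
$$\eta_0=n^{-3/4+3\delta},\qquad\eta_1=n^{-3/4-10\delta},\qquad\eta_2=n^{-3/4-13\delta}.$$
By (I1), for each $z\in\mathcal W$, w.v.h.p.
$$f_z(\eta_0)\asymp n^{4\delta},\qquad|G_{ab}(\eta_0)|\le Cn^{-1/4+\delta}+C\mathbf 1_{|a-b|=n}.\tag{2}$$

## 3. The Gaussian model

Let $Y$ have independent centered Gaussian entries, with $(\operatorname{Re}y_{ij},\operatorname{Im}y_{ij})$ having the same covariance as $(\operatorname{Re}x_{ij},\operatorname{Im}x_{ij})$. Fix a small constant $t>0$ and put $h=t/n$. By (A1) and (B),
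$$Y=A+\sqrt h\,\Xi,$$
where $A$ is Gaussian and independent of $\Xi$. It has independent entries, with the flat variance matrix $S_0=S-h\mathbf 1\mathbf 1^T$.

Entrywise, $(1-t/s_*)S\le S_0\le(1-t/s^*)S$. Hence
$$\varrho(S_0)\ge1-t/s_*,\qquad\|S_0^k\mathbf 1\|_\infty+\|(S_0^T)^k\mathbf 1\|_\infty\le C(1-t/s^*)^k.\tag{3}$$
Normalize $t\langle\mathbf l\rangle=t\langle\mathbf r\rangle=1$. Then $\mathbf r=(1-S_0)^{-1}\mathbf 1$ and $\mathbf l=(1-S_0^T)^{-1}\mathbf 1$. Put
$$\alpha=t\langle\mathbf{lr}\rangle,\qquad b_*=t^2\langle\mathbf l^2\mathbf r^2\rangle,\qquad\text{so that}\quad N=n\alpha^2/b_*.$$

For $B\in\mathbb F^{d\times d}$ with $n-C\le d\le n$, write $Y_B=B+\sqrt h\,\Xi$ and $R(z)=(B-z)^{-1}$. Define
$$a(z,w)=h\operatorname{Tr}R(z)R(w)^*,\qquad\epsilon(z)=1-a(z,z),$$
$$\kappa(z,w)=h\operatorname{Tr}R(z)R(w)R(w)^*,\qquad b(z)=nh^2\operatorname{Tr}\big(R(z)R(z)^*\big)^2.$$
Call $B$ *regular* if, uniformly for $z,w\in\mathcal W$:

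* **(R1)** $\|B\|+\|R(z)\|\le C$.
* **(R2)** $\epsilon(z)=\alpha u+O(n^{-3/5})$ and $b(z)=b_*+O(n^{-1/4})$.
* **(R3)** $|\kappa(z,w)|\ge c$ and $|\kappa(z,z)|=\alpha+o(1)$.

All estimates for regular matrices are uniform, given these constants and the $o(1)$ rate. Changing the resolvents by matrices of bounded rank and norm changes $a,\kappa,b$ by $O(1/n)$, and so preserves regularity.

For regular $B$ we have $\epsilon(z)\asymp u$ and
$$\frac{n\epsilon(z)^2}{2b(z)}=\frac{Nu^2}2+o(1).\tag{4}$$
Cauchy–Schwarz and the resolvent identity give
$$\operatorname{Re}(1-a(z,w))\ge\frac{\epsilon(z)+\epsilon(w)}2,\qquad1-a(z,w)=\epsilon(w)-(z-w)\kappa(z,w).\tag{5}$$

**Lemma 3.** If $t$ is small enough, $A$ is regular w.v.h.p.

*Proof.* We work on the annulus $\mathcal A=\{||z|-1|<t/(10s^*)\}$.

(R1). The bound on $\|A\|$ is standard. Realize $\mathsf s_\nu=\mathsf c_\nu+\mathsf c_\nu^*$ with creation operators satisfying $\mathsf c_\nu^*\mathsf c_{\nu'}=\delta_{\nu\nu'}$. Then $A_{\rm free}=L_++L_-$, where $L_+=\sum A_\nu\otimes\mathsf c_\nu$ and $L_-=\sum A_\nu\otimes\mathsf c_\nu^*$. Direct multiplication gives
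$$\|L_+^k\|^2=\|(S_0^T)^k\mathbf 1\|_\infty,\qquad\|L_-^k\|^2=\|S_0^k\mathbf 1\|_\infty,\qquad L_-L_+=\operatorname{diag}(\mathbb EA_{ii}^2)\otimes1.$$
By (3), the operators $(z-L_\pm)^{-1}$ are bounded on $\mathcal A$. Since
$$z(z-A_{\rm free})=(z-L_-)(z-L_+)+O(1/n),$$
so is $(z-A_{\rm free})^{-1}$. Now (I3) and a net give $\sup_{\mathcal A}\|R\|\le C$ w.v.h.p.

(R2). For small $t$, (3) shows that (I1) applies to the rescaled matrix $A/\sqrt{\varrho(S_0)}$ for all $z\in\mathcal A$. Put $q=|z|^2$, $\mathbf r_q=(q-S_0)^{-1}\mathbf 1$ and $\mathbf l_q=(q-S_0^T)^{-1}\mathbf 1$. The first equation in (1), for $S_0$, reads
$$(q-S_0^T)v_1=\eta-v_1(\eta+S_0v_2)(\eta+S_0^Tv_1),$$
and the second is symmetric. Since $v_i=O(\eta)$, we get $v_1=\eta\mathbf l_q+O(\eta^3)$ and $v_2=\eta\mathbf r_q+O(\eta^3)$. Substituting once more gives
$$\langle v_i\rangle=\eta\langle\mathbf r_q\rangle-\eta^3q^2\langle\mathbf l_q^2\mathbf r_q^2\rangle+O(\eta^5).$$
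The averaged bound in (I1) and the bound on $\|R\|$ therefore yield
$$\tfrac1n\operatorname{Tr}RR^*-\tfrac{\eta^2}n\operatorname{Tr}(RR^*)^2=\langle\mathbf r_q\rangle-\eta^2q^2\langle\mathbf l_q^2\mathbf r_q^2\rangle+O_\prec\big(\eta^4+(n\eta^2)^{-1}\big).$$
Use this for $\eta=n^{-1/6}$ and $\eta=2n^{-1/6}$, on a net of $z$. With $\mathfrak a(q)=t\langle\mathbf r_q\rangle$, we obtain w.v.h.p., uniformly on $\mathcal A$,
$$a(z,z)=\mathfrak a(q)+O(n^{-3/5}),\qquad b(z)=t^2q^2\langle\mathbf l_q^2\mathbf r_q^2\rangle+O(n^{-1/4}).$$
Since $\mathfrak a(1)=1$ and $\mathfrak a'(1)=-\alpha$, (R2) follows.

(R3). On the same event, the functions $a(z,\bar\zeta)-\mathfrak a(z\zeta)$ are holomorphic and uniformly bounded on $\mathcal A^2$. They tend to zero on $\{\zeta=\bar z\}$, which is a set of uniqueness. By Montel's theorem they tend to zero locally uniformly, together with their derivatives.

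Since $\kappa(z,w)=(a(z,w)-a(w,w))/(z-w)$, it follows for $z,w\in\mathcal W$ that
$$|\kappa(z,w)|=\left|\frac{\mathfrak a(e^{i\varphi})-1}{e^{i\varphi}-1}\right|+o(1),\qquad\varphi=\arg(z\bar w).$$
The series $\mathfrak a(q)=\sum_{k\ge0}t\langle S_0^k\mathbf 1\rangle q^{-k-1}$ has nonnegative coefficients with sum one. Hence $\alpha\ge1$ and $\operatorname{Re}(1-\mathfrak a(e^{i\varphi}))\ge t(1-\cos\varphi)$. The modulus of the quotient is also $\alpha+O(|\varphi|)$. These facts give (R3). ∎

## 4. Two Gaussian estimates

Let $[z]$ be the list $(z)$ if $\beta=2$, and the list $(z,\bar z)$ if $\beta=1$.

**Lemma 4.** For regular $B$ and fixed $k$, uniformly in $z_1,\dots,z_k\in\mathcal W$,
$$D_B:=\mathbb E\prod_{i=1}^k\frac{|\det(Y_B-z_i)|^2}{|\det(B-z_i)|^2}=(1+o(1))\prod_i\frac1{\epsilon(z_i)}\prod_{i<j}\prod_{w\in[z_j]}\frac1{|1-a(z_i,w)|^2}.$$

*Proof.* Put $B_i=B-z_i$, $B_{k+i}=\overline{B_i}$ and $R_i=B_i^{-1}$. Let $\mathcal E$ be the set of all pairs $i<j\le2k$ if $\beta=1$, and the set of pairs $i\le k<j$ if $\beta=2$. For $e=(i,j)$ put $\tau_e=1-h\operatorname{Tr}R_iR_j^T$. The claim is that $D_B\prod_e\tau_e\to1$.

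*Duality.* Write the $2k$ determinants as Berezin integrals over anticommuting vectors $\bar\theta_i,\theta_i$. Averaging over $\Xi$ produces the factor
$$\exp\Big(-h\sum_{\mathcal E}(\bar\theta_i\cdot\bar\theta_j)(\theta_i\cdot\theta_j)\Big)=\mathbb E_Q\exp\sum_{\mathcal E}\big(Q_{ij}\,\bar\theta_i\cdot\bar\theta_j-\bar Q_{ij}\,\theta_i\cdot\theta_j\big).$$
Here the $Q_e$ are independent circular complex Gaussians of variance $h$. Extend $Q$ to an antisymmetric matrix, zero on the remaining pairs, and identify it with $Q\otimes I_d$. Put $\mathcal B=\bigoplus B_i$ and $\mathcal R=\mathcal B^{-1}$. Integrating out $\bar\theta,\theta$ gives $D_B=\mathbb E_Q\mathcal P(Q)$, where
$$\mathcal P(Q)=\frac{\operatorname{Pf}\mathcal M(Q)}{\operatorname{Pf}\mathcal M(0)},\qquad\mathcal M(Q)=\begin{pmatrix}Q&\mathcal B\\-\mathcal B^T&-\bar Q\end{pmatrix}.$$
Thus
$$\mathcal P^2=\det(1+K),\qquad K=\begin{pmatrix}0&\mathcal R^T\bar Q\\\mathcal RQ&0\end{pmatrix}.$$

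Write $|Q|^2=\sum_e|Q_e|^2$ and $\epsilon_0=\min_i\epsilon(z_i)$. Since $\operatorname{Tr}K=0$, we have $|\det(1+K)|^2\le e^{\|K\|_{\rm HS}^2}$. Also $\|K\|_{\rm HS}^2\le4(1-\epsilon_0)|Q|^2/h$. Therefore
$$e^{-|Q|^2/h}|\mathcal P(Q)|\le e^{-\epsilon_0|Q|^2/h}.\tag{6}$$
We may thus insert a smooth cutoff $\vartheta(Q)$, equal to one near zero and supported in a small fixed ball, at a cost $O(e^{-c\sqrt n})$. On that ball, expanding the logarithm gives
$$e^{-|Q|^2/h}\mathcal P=e^{-\sum_e\tau_e|Q_e|^2/h}\,e^\Psi,\qquad\Psi=-\sum_{j\ge2}\frac{\operatorname{Tr}K^{2j}}{4j}.$$
Derivatives of $\Psi$ of order $j$ are $O(n|Q|^{(4-j)_+})$.

*Evaluation.* For $F\in C_c^\infty(\mathbb C)$, the Cauchy–Pompeiu formula gives
$$\tau\int e^{-\tau|q|^2/h}F(q)\frac{d^2q}{\pi h}=F(0)+\int e^{-\tau|q|^2/h}\,\partial_qF\,\frac{d^2q}{\pi\bar q}.$$
Apply it in each variable $Q_e$. Up to a negligible error,
$$D_B\prod_e\tau_e=1+\sum_{\emptyset\ne J\subset\mathcal E}\int_{\mathbb C^J}e^{-\sum_{e\in J}\tau_e|Q_e|^2/h}\,\partial^J(\vartheta e^\Psi)\prod_{e\in J}\frac{d^2Q_e}{\pi\bar Q_e},$$
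where the variables outside $J$ are set to zero. Terms in which $\vartheta$ is differentiated are negligible by (6).

In the other terms substitute $Q=(n\epsilon_0)^{-1/2}q$. The expression $\partial^J\prod d^2Q_e/\bar Q_e$ is invariant under this scaling. Every $q$-derivative of $\Psi$ of positive order is $O\big((1+|q|)^3/(n\epsilon_0^2)\big)$. By (6), each integral is $O(1/(n\epsilon_0^2))=O(1/\log n)$. ∎

From now on $(\mathbb F,m)$ is one of $(\mathbb C,1)$, $(\mathbb R,1)$, $(\mathbb R,2)$. The self-adjoint $m\times m$ matrices form a real space of dimension $m'=m(m+1)/2$, which we equip with the measure $dH=\prod_{i\le j}dH_{ij}$.

**Lemma 5.** Let $W$ be a centered Gaussian element of the real vector space $\mathbb F^{d\times m}$, whose covariance $\Sigma$ satisfies $c\le n\Sigma\le C$. Let $W^*W$ have mean $\Gamma$, covariance $\mathcal K/n$ and density $\mathsf p$. Then $c\le\mathcal K\le C$, and $\Gamma,\mathcal K$ are Lipschitz functions of $n\Sigma$ in operator norm. Moreover:

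1. $\mathsf p(I)\le Cn^{m'/2}e^{-cn\|I-\Gamma\|^2}$.
2. If $\|I-\Gamma\|\le n^{-2/5}$, then $\mathsf p(I)$ is $1+o(1)$ times the density at $I$ of the Gaussian law with mean $\Gamma$ and covariance $\mathcal K/n$.
3. Under the same condition, a quadratic form $F$ of bounded norm satisfies
$$\mathbb P\big(|F(W)-\mathbb EF(W)|>n^{-1/5}\,\big|\,W^*W=I\big)\le e^{-\sqrt n}.$$

*Proof.* For self-adjoint $\Theta$, let $\hat\Theta$ be the map $W\mapsto W\Theta$, and put $\tilde\Theta=n\Sigma^{1/2}\hat\Theta\Sigma^{1/2}$. Then
$$\Lambda(\Theta):=\tfrac1n\log\mathbb Ee^{n\operatorname{Tr}\Theta W^*W}=-\tfrac1{2n}\log\det(1-2\tilde\Theta).$$
The operator $\tilde\Theta$ has norm at most $C\|\Theta\|$, and at least $d$ of its singular values exceed $c\|\Theta\|$. So $\Lambda$ has bounded derivatives near zero, and the claims about $\Gamma=\nabla\Lambda(0)$ and $\mathcal K=\nabla^2\Lambda(0)$ follow.

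The characteristic function of $\sqrt n(W^*W-\Gamma)$ is bounded by $(1+c\|\Theta\|^2/n)^{-d/4}$, and it is asymptotically Gaussian on compact sets. Fourier inversion gives a uniform local central limit theorem, and in particular $\sup\mathsf p\le Cn^{m'/2}$.

For small $\Theta$, the law tilted by $e^{n\operatorname{Tr}\Theta W^*W}$ is a Gaussian law of the same type. If $\mathsf p_\Theta$ is the density of $W^*W$ under it, then
$$\mathsf p(I)=e^{n(\Lambda(\Theta)-\operatorname{Tr}\Theta)}\,\mathsf p_\Theta(I).$$
For part 1, take $\Theta=c(I-\Gamma)$. For part 2, solve $\nabla\Lambda(\Theta)=I$. Then $\Theta=O(n^{-2/5})$, and the cubic error in the exponent is $O(n^{-1/5})$.

For part 3, take $F$ real and tilt by $e^{n\lambda F}$. Part 2 gives $\mathsf p(I)\ge e^{-Cn^{1/5}}$, so
$$\mathbb E\big[e^{n\lambda(F-\mathbb EF)}\,\big|\,W^*W=I\big]\le Cn^{m'/2}e^{Cn\lambda^2+Cn^{1/5}}.$$
Choose $\lambda=\pm n^{-1/4}$ and use Markov's inequality. ∎

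## 5. Eigenvalue counts in the Gaussian model

### 5.1. Partial Schur decomposition

Let $\nu(dV)=\delta(V^*V-I)\,dV$, a measure on orthonormal frames $V\in\mathbb F^{d\times m}$. Complete $V$ to an orthonormal basis $(V,V_\perp)$ and put $B_V=V_\perp^*BV_\perp$. For a positive $m\times m$ matrix or scalar $Q$, let $\phi_Q$ be the density of $\Xi Q^{1/2}\in\mathbb F^{d\times m}$.

An $m$-dimensional invariant subspace puts $Y_B$ in the form $\begin{pmatrix}T&*\\0&Y'\end{pmatrix}$. Let $\Phi$ be a nonnegative or bounded function of the spectra of $T$ and $Y'$. Summing over all such subspaces,
$$\mathbb E\sum\Phi(T,Y')=c_0\int dT\int\nu(dV)\,\phi_h(BV-VT)\,\mathbb E\Big[\Phi(T,Y_{B_V})\prod_{w\in\operatorname{spec}T}|\det(Y_{B_V}-w)|^\beta\Big].\tag{7}$$
Here $c_0=1$ for $(\mathbb R,1)$, and $c_0=1/\pi$ in the other two cases.

This is the area formula. Moving the subspace in a direction $K$ changes the lower left block by $KT-Y'K$, and the real Jacobian of this map is the product in (7). The upper right block integrates out. The volume on the Grassmannian is the image of $c_0\nu$. For example, for $(\mathbb R,2)$ the total mass of $\nu$ is $|\mathbb S^{d-1}||\mathbb S^{d-2}|/4$, and the Grassmannian has volume $|\mathbb S^{d-1}||\mathbb S^{d-2}|/(4\pi)$.

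Let $W$ solve $BW-WT=\sqrt h\,\Xi$, and let $\mathsf p_T$ be the density of $W^*W$. A linear change of variables gives
$$\prod_{w\in\operatorname{spec}T}|\det(B-w)|^\beta\,\phi_h(BV-VT)\,\nu(dV)=\mathsf p_T(I)\,\mathbb P(W\in dV\mid W^*W=I).\tag{8}$$
If $B$ is regular and $T$ is bounded with spectrum in $\mathcal W$, then $W\mapsto BW-WT$ has bounded inverse, as one sees by triangularizing $T$. In that case Lemma 5 applies.

For $\beta=2$, take $m=1$, $T=T_0=z$ and $\mathcal W_+=\mathcal W$.

For $\beta=1$, take $m=2$ and $\mathcal W_+=\mathcal W\cap\{\operatorname{Im}z>0\}$. Up to conjugation by a reflection, the real matrices with eigenvalues $z=x+iy$ and $\bar z$, where $y>0$, are
$$T_s=\begin{pmatrix}x+s_1&s_2+\omega\\s_2-\omega&x-s_1\end{pmatrix},\qquad s\in\mathbb R^2,\quad\omega=\sqrt{y^2+|s|^2}.$$
Counting both signs of $\omega$, we have $dT=8(y/\omega)\,d^2z\,d^2s$.

Define
$$\mathfrak m_{B,z}(dV)=\frac{|\det(B-z)|^2}\pi\,\nu(dV)\times\begin{cases}\phi_h(BV-zV),&\beta=2,\\[2pt]\displaystyle8\int\frac y\omega\,\phi_h(BV-VT_s)\,d^2s,&\beta=1.\end{cases}$$
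In both cases (7) becomes a formula for a sum over eigenvalues of $Y_B$:
$$\mathbb E\sum_{\lambda\in\mathcal W_+}\Phi(\lambda,Y')=\int_{\mathcal W_+}d^2z\int\mathfrak m_{B,z}(dV)\,\mathbb E\Big[\Phi(z,Y_{B_V})\frac{|\det(Y_{B_V}-z)|^2}{|\det(B-z)|^2}\Big].\tag{9}$$

Call $V$ *typical* for $(B,z)$ if
$$\Big|\det\big(V^*R(z')V\big)-\prod_{w\in[z]}\kappa(z',w)\Big|\le n^{-1/6}\quad\text{for all }z'\in\mathcal W.$$
With $R=R(z')$, the Schur complement formulas are
$$\det(B_V-z')=\det(B-z')\det(V^*RV),\qquad V_\perp(B_V-z')^{-1}V_\perp^*=R-RV(V^*RV)^{-1}V^*R.\tag{10}$$
Together with (R3), they show that $B_V$ is regular whenever $B$ is regular and $V$ is typical.

**Lemma 6.** Let $B$ be regular and $z\in\mathcal W_+$. The total mass of $\mathfrak m_{B,z}$ is $O(\sqrt n)$, and the atypical frames have mass at most $e^{-n^{1/10}}$. Moreover,
$$\int_{\rm typical}|\det(V^*R(z)V)|^2\,\mathfrak m_{B,z}(dV)=J\,\epsilon(z)\psi(z).$$
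Here $J\le1+o(1)$ always, and $J=1+o(1)$ if $\beta=2$ or $\operatorname{Im}z\ge n^{-1/2}\log n$.

*Proof.* Put
$$g(z)=\sqrt{\frac n{2\pi b_*}}\,e^{-Nu^2/2}.$$
Then $\alpha^2g/\pi=(1+o(1))\epsilon\psi$ and $g\ge e^{-n^{2\delta}}$.

*The case $\beta=2$.* Here $W=\sqrt hR(z)\Xi$, so $\Gamma=1-\epsilon(z)$, $\mathcal K=b(z)$ and $\mathbb EW^*R(z')W=\kappa(z',z)$. By (8), Lemma 5(2) and (4), the total mass is $(1+o(1))g/\pi$. Lemma 5(3), applied on a net of $z'$, bounds the atypical mass. Now use (R3).

*The case $\beta=1$.* For a large constant $C_1$, the region $|s|\ge C_1$ has mass at most $e^{-n}$. Indeed, in that region $\|BV-VT_s\|_{\rm HS}\ge|s|$, while the remaining factors, integrated over $V$, are at most $C^n$.

For $|s|\le C_1$ we compute $\Gamma$. Write symmetric matrices as
$$H=H_0I+\begin{pmatrix}H_1&H_2\\H_2&-H_1\end{pmatrix},\qquad H'=(H_1,H_2),\qquad dH=2\,dH_0\,d^2H'.$$
Let $\mathsf e$ be a unit vector with $T_s\mathsf e=z\mathsf e$, and put $\zeta=\mathsf e^T\mathsf e$. After a rotation, $s=(0,|s|)$ and $\mathsf e$ is proportional to $(\sqrt{\omega+|s|},\,i\sqrt{\omega-|s|})^T$. Thus $|\zeta|=|s|/\omega$ and $|\zeta|^2/(1-|\zeta|^2)=|s|^2/y^2$.

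Since $W\mathsf e=\sqrt hR(z)\Xi\mathsf e$, the matrix $\Delta=\Gamma-a(z,z)I$ satisfies
$$\mathsf e^*\Delta\mathsf e=0,\qquad\mathsf e^T\Delta\mathsf e=\theta\zeta,\qquad\theta:=a(z,\bar z)-a(z,z)=2iy\,\kappa(z,\bar z).$$
Also $\operatorname{Re}\theta=-\frac h2\|R(z)-R(\bar z)\|_{\rm HS}^2=O(y^2)$. Abbreviate $\kappa=\kappa(z,\bar z)$. Computing in the basis $(\mathsf e,\bar{\mathsf e})$ gives
$$\det\Delta=-\frac{|\theta\zeta|^2}{1-|\zeta|^2}=-4|\kappa|^2|s|^2,\qquad\operatorname{Tr}\Delta=-\frac{2|\zeta|^2\operatorname{Re}\theta}{1-|\zeta|^2}=O(|s|^2).$$
Consequently, uniformly in $y>0$,
$$\Gamma_0=1-\epsilon(z)+O(|s|^2),\qquad0\le|\Gamma'|^2-4|\kappa|^2|s|^2\le C|s|^4.\tag{11}$$
By Lemma 5(1), the region $n^{-0.41}\le|s|\le C_1$ has mass at most $Cn^{3/2}e^{-cn^{0.18}}$.

At $s=0$ the law of $W$ is invariant under right multiplication by $SO(2)$. In the coordinates $(H_0,H')$ we therefore have $\mathcal K=\operatorname{diag}(b(z),b',b')$ for some $b'\asymp1$. Since $\|T_s-T_0\|\le2|s|$, the covariance at $s$ differs from this by $O(|s|)$. For $|s|\le n^{-0.41}$, Lemma 5(2), (4) and (11) give
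$$\mathsf p_{T_s}(I)=(1+o(1))\,\frac{g(z)}2\,\frac n{2\pi b'}\,e^{-2n|\kappa|^2|s|^2/b'}.\tag{12}$$
Integrating against $\frac8\pi\frac y\omega\,d^2s$ gives the total mass $(J_0+o(1))\,g/(\pi|\kappa|^2)$. Here $J_0$ is the average of $y/\omega$ over a centered Gaussian $s$ of variance $\asymp1/n$. So $J_0\le1$, and $J_0\to1$ if $y\ge n^{-1/2}\log n$.

Finally, at $s=0$ the matrix $\mathbb EW^*R(z')W$ equals $\operatorname{diag}(\kappa(z',z),\kappa(z',\bar z))$ in the orthonormal basis $(\mathsf e,\bar{\mathsf e})$. At $s$ it differs from this by $O(|s|)$. Lemma 5(3) again bounds the atypical mass. On typical frames, $|\det(V^*R(z)V)|^2=(1+o(1))\alpha^2|\kappa|^2$. ∎

### 5.2. Factorial moments

**Proposition 7.** Fix $k$ and a regular $A$. There is a function $\rho_k$ such that, for every Borel set $U\subset\mathcal W_+^k$, the expected number of $k$-tuples of distinct eigenvalues of $Y_A$ in $U$ is $\int_U\rho_k+o(1)$. It satisfies $0\le\rho_k\le C\prod_i\psi(z_i)$. Moreover,
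$$\rho_k=(1+o(1))\prod_i\psi(z_i)$$
uniformly when all $|z_i-z_j|\ge n^{-1/2+2\delta}$ for $i\ne j$, and all $|\operatorname{Im}z_i|\ge n^{-1/2}\log n$.

*Proof.* Apply (9) $k$ times, with $B_0=A$ and $B_j=(B_{j-1})_{V_j}$. At step $j$, include the determinants from the earlier steps in $\Phi$, using
$$\det(Y_{B_{j-1}}-z_i)=\det(Y'-z_i)\prod_{w\in[z_j]}(w-z_i).$$
At each step we discard the atypical frames, so every $B_j$ is regular.

To bound the discarded part, let $B$ be regular and let $V$ be any frame. The leading coefficient of the polynomial
$$\zeta\mapsto\prod_{i\le j}\det(Y_B+\zeta VV^*-z_i),$$
which has degree $jm$, is distributed as $\prod_{i\le j}\det(Y_{B_V}-z_i)$. Interpolate at $jm+1$ small fixed real values of $\zeta$. For these values $B+\zeta VV^*$ is regular, so Lemma 4 and (5) give
$$\mathbb E\prod_{i\le j}|\det(Y_{B_V}-z_i)|^2\le n^C\prod_{i\le j}|\det(B-z_i)|^2.$$
There are at most $n^k$ choices for the remaining eigenvalues. By Lemma 6 and (10), the discarded part is at most $n^Ce^{-n^{1/10}}$.

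By (10), the retained part has density
$$\rho_k=\prod_{i<j}\prod_{w\in[z_j]}|z_i-w|^2\int_{\rm typical}D_{B_k}\prod_{i\le j}\big|\det\big(V_j^*(B_{j-1}-z_i)^{-1}V_j\big)\big|^2\prod_j\mathfrak m_{B_{j-1},z_j}(dV_j).$$
The functions $a,\kappa$ of each $B_j$ differ from those of $A$ by $O(1/n)$. Use Lemma 4 for $D_{B_k}$, typicality for the factors with $i<j$, and Lemma 6 for the factors with $i=j$. This gives
$$\rho_k=J^{(k)}\prod_i\psi(z_i)\prod_{i<j}\prod_{w\in[z_j]}\left|\frac{(z_i-w)\kappa(z_i,w)}{1-a(z_i,w)}\right|^2.$$
Here $J^{(k)}\le1+o(1)$, and $J^{(k)}=1+o(1)$ when all $|\operatorname{Im}z_i|\ge n^{-1/2}\log n$. By (5) and (R3), each quotient has modulus at most $3$. Its modulus is $1+o(1)$ when $|z_i-z_j|\ge n^{-1/2+2\delta}$, because $|z_i-w|\ge|z_i-z_j|$ for $w\in[z_j]$. ∎

**Lemma 8.** If $\beta=1$, then with probability $1-o(1)$ the matrix $Y$ has no real eigenvalue in $\mathcal W$.

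*Proof.* By symmetry it suffices to treat $\mathcal I=\mathcal W\cap(0,\infty)$. Put $\mathcal N=\mathcal N_Y(\mathcal I)$, condition on a regular $A$, and use (7) with $m=1$.

By Lemma 5, the measure (8) with $T=x\in\mathcal I$ has mass at most $C\sqrt n\,e^{-cnu(x)^2}$. Outside a set of mass $e^{-n^{1/10}}$, we have $V^TR(z')V=\kappa(z',x)+O(n^{-1/6})$ for all $z'\in\mathcal W$, and then $B_V$ is regular.

Iterate twice, as in Proposition 7, and bound the determinants by Cauchy–Schwarz and Lemma 4 with $k=1$. With $u_i=u(x_i)$, this yields
$$\mathbb E\,\mathcal N(\mathcal N-1)\le C\iint_{\mathcal I^2}\frac{n|x_1-x_2|}{\sqrt{u_1u_2}}\,e^{-cn(u_1^2+u_2^2)}\,dx_1dx_2+o(1)=o(1).$$
For the last step, rescale $u_i$ by $\sqrt n$ and note that $\sqrt n\,u_i\ge c\sqrt{\log n}$.

Next consider the signed count $\mathcal S=\sum_{\lambda\in\mathcal I}\operatorname{sgn}\det(\lambda-Y')$. We have $\mathbb E\det(x-Y_{A_V})=\det(x-A_V)$. So (7), (8) and (10) give
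$$|\mathbb E\mathcal S|\le C\int_{\mathcal I}\sqrt n\,e^{-cnu^2}dx=o(1).$$
The summands are the signs of the derivative of the characteristic polynomial at consecutive real roots, so they alternate. Hence $|\mathcal S|\le1$. Furthermore $\mathcal S=\mathbf 1\{\mathcal N\text{ odd}\}$, unless $Y$ has a real eigenvalue to the right of $\mathcal I$. After averaging over $A$, that event has probability $o(1)$ by (I2). Thus $\mathbb P(\mathcal N=1)$ and $\mathbb P(\mathcal N\ge2)$ both tend to zero. ∎

**Proof of Theorem 2 for $Y$.** On $\mathcal W$ we have $\psi\le Cn^{7/8}$. So every disc of radius $n^{-1/2+2\delta}$ has $\mu$-mass $o(1)$, and the configurations excluded in Proposition 7 contribute $o(1)$ to the integrals over products of the $\Omega_j$.

The mixed factorial moments of the counts $\mathcal N_{Y_A}(\Omega_j\cap\mathcal W_+)$ therefore converge to $\prod_j(\beta\mu_j/2)^{k_j}$, uniformly over regular $A$. This gives the Poisson limit for these counts. Lemmas 3 and 8, and conjugation symmetry when $\beta=1$, finish the proof. ∎

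The case $k=1$ and Lemma 8 also give
$$\mathbb P\big(\mathcal N_Y(\mathcal C^\ell)>0\big)\to0.\tag{13}$$

## 6. The pseudospectrum avoids the boundary

**Proposition 9.** Let $z\in\mathcal W$. If $\beta=1$, assume $|\operatorname{Im}z|\ge n^{-1/2-2\delta}$. Then
$$\mathbb P\big(\sigma_1(Y-z)\le\eta_1\big)\le Cn^{-1-12\delta}\psi(z)+n^{-10}.$$

*Proof.* We may take $z\in\mathcal W_+$, with $m$ and $T_0$ as in Section 5.1. Let $\Xi'\in\mathbb F^{n\times m}$ be standard Gaussian and independent of $Y$. Let $Z$ solve $YZ-ZT_0=\Xi'$, and put
$$H=Z^*Z,\qquad P=H^{-1/2},\qquad V=ZP,\qquad T=P^{-1}T_0P.$$
Then $V$ is a frame and $YV-VT=\Xi'P$. Let $p_1\le p_m$ be the extreme eigenvalues of $P$. For a large constant $C$ define
$$\mathcal H=\{p_1\le C\eta_1,\ p_m\le C\eta_0,\ \|T\|\le C\}.$$

*Step 1: reduction to $\mathcal H$.* Fix $Y$ with $\sigma_1(Y-z)\le\eta_1$, $\|Y\|\le C$ and $f_z(\eta_0)\ge2$. We claim that $\mathcal H$ has conditional probability at least $c$.

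Let $\mathsf e$ be a unit eigenvector of $T_0$ for $z$. Then $w=Z\mathsf e$ is a circular complex Gaussian vector. Its covariance $\Sigma_w$ has eigenvalues $\sigma_j^{-2}$, where $\sigma_j=\sigma_j(Y-z)$. So $p_1^{-1}\ge\|w\|\ge c/\eta_1$ with probability as close to one as we wish, if $c$ is small. This settles $\beta=2$.

For $\beta=1$ we have $\operatorname{Tr}H=2\|w\|^2$ and $\det H=\|w\|^4-|w^Tw|^2$. By Wick's formula,
$$\mathbb E\det H\ge(\operatorname{Tr}\Sigma_w)^2-\operatorname{Tr}\Sigma_w^2\ge\operatorname{Tr}\Sigma_w\sum_{j\ge2}\sigma_j^{-2}\ge\eta_0^{-2}\operatorname{Tr}\Sigma_w.$$
The variable $\det H$ is a nonnegative Gaussian polynomial of degree four. By hypercontractivity and the Paley–Zygmund inequality, it exceeds half its mean with probability bounded below. Combining this with Markov's inequality for $\operatorname{Tr}H$, we get $p_2^{-2}\ge\det H/\operatorname{Tr}H\ge c\eta_0^{-2}$ with probability bounded below. Finally, $\|T\|\le\|Y\|+\|\Xi'\|p_2$. This proves the claim.

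By (2) and Lemma 3, it now suffices to bound $\mathbb P(\mathcal H\mid A)$ for regular $A$.

*Step 2: the density of $H$.* Given $Y$, the density of $Z$ is $|\det(Y-z)|^2\phi_I(YZ-ZT_0)$. In polar coordinates,
$$dZ=(\det H)^{\beta n/2}\,\nu(dV)\,d^\times H,\qquad d^\times H=\frac{dH}{(\det H)^{(m+1)/2}}.$$
Given $A$, the density of $H$ with respect to $d^\times H$ is therefore
$$\mathsf q(H)=\int\nu(dV)\,\phi_{h+P^2}(AV-VT)\ \tilde{\mathbb E}|\det(Y-z)|^2.\tag{14}$$
Here $\tilde{\mathbb E}$ refers to the law of $Y$ reweighted by $\phi_{P^2}(YV-VT)$ and normalized.

By $SO(2)$ invariance we may take $P$ diagonal. Under $\tilde{\mathbb E}$, the columns $E_j$ of $E=YV-VT$ are independent Gaussian vectors. Their means are $\frac{p_j^2}{h+p_j^2}(AV-VT)_j$, which have norm $O(np_j^2)$ on $\mathcal H$. Their covariances are scalar and at most $p_j^2$. The matrix $YV_\perp$ is independent of $E$ and keeps its original law.

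*Step 3: the determinant.* Consider independent columns $\mathbf c_j=\mathbf b_j+\sqrt{h_j}\,\xi_j$, with $\mathbf b_j\in\mathbb C^n$ and $\xi_j$ standard Gaussian in $\mathbb F^n$. Let $\mathsf G$ be the Gram matrix of the $\mathbf b_j$. Multilinearity and orthogonality give
$$\mathbb E|\det(\mathbf c_1,\dots,\mathbf c_n)|^2=\sum_J|J|!\,\det\mathsf G_{J^cJ^c}\prod_{j\in J}h_j=\int_0^\infty e^{-\tau}\det\big(\mathsf G+\tau\operatorname{diag}(h_j)\big)\,d\tau.$$
Take the last $n-m$ columns to be $(Y-z)V_\perp$, and write $\epsilon=\epsilon(z)$. By interlacing and (R1),
$$\det\big(V_\perp^*(A-z)^*(A-z)V_\perp+\tau h\big)\le C|\det(A-z)|^2e^{\tau(1-\epsilon)}.$$
Fischer's inequality now gives
$$\mathbb E\big|\det\big(\mathbf c_1,\dots,\mathbf c_m,(Y-z)V_\perp\big)\big|^2\le\frac C\epsilon|\det(A-z)|^2\prod_{j\le m}\Big(\|\mathbf b_j\|^2+\frac{h_j}\epsilon\Big).\tag{15}$$

We apply this to $(Y-z)V=V(T-z)+E$. For $\beta=2$ this is the single column $E$.

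For $\beta=1$, multiply on the right by a unitary matrix $(\mathsf e_1,\mathsf e_2)$ with $(T-z)\mathsf e_1=0$. The two columns become $E\mathsf e_1$ and $\mathbf c+E\mathsf e_2$, where $\mathbf c$ is deterministic and $\|\mathbf c\|\le\|T-z\|$. The determinant is then a linear combination, with bounded coefficients, of determinants whose first two columns are $(E_1,\mathbf c)$, $(E_2,\mathbf c)$ or $(E_1,E_2)$. Inequality (15) applies to each of them.

Put $\theta=n^2p_m^4+p_m^2/\epsilon$. Using (8) in (14), we obtain on $\mathcal H$
$$\mathsf q(H)\le\frac{C\theta}\epsilon\,\mathsf p_{T,P}(I)\,\big(\|T-z\|^2+\theta\big)^{m-1}.\tag{16}$$
Here $\mathsf p_{T,P}$ is defined like $\mathsf p_T$, with $h$ replaced by $h+P^2$. This replacement changes $n\Sigma$, and hence $\Gamma$ and $\mathcal K$, by $O(np_m^2)$.

*Step 4: integration.* Suppose $p_m\le Cn^{-3/4-\delta}$. Then $\theta\le C\sqrt n\,p_m^2\le1/n$. Moreover, a change of $O(np_m^2)$ in $\epsilon$ alters the exponent (4) by $o(1)$. Recall also that $g/\epsilon\asymp\psi$.

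For $\beta=2$, Lemma 5(2) thus gives $\mathsf p_{T,P}(I)\le Cg(z)$. Hence
$$\mathbb P(\mathcal H\mid A)\le C\psi\sqrt n\int_0^{C\eta_1}p_1\,dp_1\le Cn^{-1-20\delta}\psi.$$

For $\beta=1$ we have $T=T_{(0,s)}$, where now $s\ge0$ is a scalar determined by $\omega\pm s=y(p_2/p_1)^{\pm1}$. In particular $\|T-z\|\le C\omega$. After integrating over rotations,
$$d^\times H=C\,\frac{s\,ds}{y\omega}\,\frac{dp_1}{p_1},\qquad\frac{p_2}{p_1}\le\frac{2\omega}y\le2n^{2\delta}(1+\sqrt n\,s).$$
On $\mathcal H$ we have $np_2^2\le Cn^{-1/2+6\delta}$. If $s>n^{-1/2+7\delta}$, then (11) and Lemma 5(1) give $\mathsf p_{T,P}(I)\le Cn^{3/2}e^{-cn^{14\delta}}$. Since $\theta\le n^Cp_1^2$, this region is negligible.

If $s\le n^{-1/2+7\delta}$, then $p_2\le Cn^{-3/4-\delta}$. The calculation of (12) gives $\mathsf p_{T,P}(I)\le Cg(z)\,ne^{-cns^2}$. By (16), this region contributes at most
$$C\psi\sqrt n\int_0^{C\eta_1}p_1\,dp_1\int_0^\infty ne^{-cns^2}\Big(\frac\omega y\Big)^2\Big(\frac\omega y+\frac1{ny^2}\Big)s\,ds\le Cn^{8\delta}\psi\sqrt n\,\eta_1^2=Cn^{-1-12\delta}\psi.\qquad∎$$

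**Corollary 10.** With probability $1-o(1)$, $\sigma_1(Y-z)\ge\eta_1/2$ for all $z\in\mathcal C$.

*Proof.* We first note the crude bound $\mathbb P(\sigma_1(Y-z)\le\tau)\le Cn^2\tau$. On that event, some column is within distance $\sqrt n\,\tau$ of the span of the others. Given the other columns, its scalar product with their unit normal has a Gaussian real or imaginary part of variance at least $h/2$. A union bound gives the claim.

Put $F(z)=\log_+(\eta_1\|(Y-z)^{-1}\|)$. Then
$$\mathbb EF(z)=\int_0^{\eta_1}\mathbb P(\sigma_1(Y-z)<\tau)\frac{d\tau}\tau\le10\log n\ \mathbb P(\sigma_1(Y-z)\le\eta_1)+Cn^{-8}.$$
The part of $\mathcal W$ excluded in Proposition 9 has area $O(n^{-1-\delta})$. Therefore
$$\mathbb E\int_{\mathcal C^\ell}F\,d^2z\le Cn^{-1-\delta}\log n=o(\ell^2).$$
By (13), with probability $1-o(1)$ the resolvent is holomorphic on $\mathcal C^\ell$. Then $F$ is subharmonic there, so $\sup_{\mathcal C}F\le(\pi\ell^2)^{-1}\int_{\mathcal C^\ell}F$. Markov's inequality finishes the proof. ∎

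## 7. General entries: proof of Theorem 2

Let $\mathcal D\subset\mathcal C$ be an $\eta_2$-net with at most $n^2$ points. Fix an integer $p\ge18/\delta$. Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. For any $\Phi:\mathbb Z_{\ge0}^L\to[0,1]$, define the following functions of a matrix:
$$\mathcal Z(X)=\sum_{z\in\mathcal D}\big(2f_z(\eta_2)\big)^p,\qquad F(X)=\Phi\big(\mathcal N_X(\Omega_1),\dots,\mathcal N_X(\Omega_L)\big)\,\chi(\mathcal Z(X)).$$

**$F$ is smooth.** If $X$ has an eigenvalue on $\mathcal C$, then $\sigma_1(X-z)\le\eta_2$ for some $z\in\mathcal D$, and so $\mathcal Z(X)\ge1$. The counts are therefore locally constant on the open set $\{\mathcal Z<1\}$. It follows that $F$ is smooth, and each of its derivatives is bounded in modulus by the same derivative of $\chi(\mathcal Z)$.

**The cutoff is harmless for $Y$.** By Corollary 10 and (2), with probability $1-o(1)$ every $z\in\mathcal D$ satisfies
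$$f_z(\eta_2)\le\sum_j\frac{\eta_2^2}{\sigma_j^2}\le5\,\frac{\eta_2^2}{\eta_1^2}f_z(\eta_1)\le5n^{-6\delta}f_z(\eta_0)\le Cn^{-2\delta}.$$
Hence
$$\mathbb E\chi(\mathcal Z(Y))\to1.\tag{17}$$

**Replacement.** Replace the entries of $X$ by those of an independent $Y$, one at a time. Every intermediate matrix has variance matrix $S$ and satisfies (A2) with uniform constants, so (2) holds for it.

The function $\eta\operatorname{Im}G_{aa}(\eta)$ is increasing, and
$$|\partial_\eta G_{ab}|=|(G^2)_{ab}|\le\eta^{-1}(\operatorname{Im}G_{aa}\operatorname{Im}G_{bb})^{1/2}.\tag{18}$$
Integrating from $\eta_2$ to $\eta_0$ and using (2), we find that w.v.h.p., for all $z\in\mathcal D$ and all $a,b$,
$$|G_{ab}(\eta_2)|\le Cn^{-1/4+17\delta}+C\mathbf 1_{|a-b|=n}.$$

Consider the step at position $(i,j)$. Put $\Lambda_{ij}=n^{-1/4+17\delta}$ for $i\ne j$, and $\Lambda_{ii}=1$. Let $\hat G(\zeta)$ be the $2\times2$ block of $G^z(\eta_2)$ on the indices $\{i,n+j\}$, when the entry at $(i,j)$ is set to $\zeta$. The resolvent identity gives
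$$\hat G(\zeta+\xi)=\hat G(\zeta)\Big(1+\begin{pmatrix}0&\xi\\\bar\xi&0\end{pmatrix}\hat G(\zeta)\Big)^{-1}.$$
The actual entry is at most $n^{-1/4}$ in modulus w.v.h.p. So the following event, which depends only on the other entries, holds w.v.h.p.:
$$\|\hat G(\zeta)\|\le C\Lambda_{ij}\quad\text{for all }|\zeta|\le n^{-1/4}\text{ and }z\in\mathcal D.$$

Work on this event. Let $\partial^k$, $1\le k\le3$, be any derivative of order $k$ in $(\operatorname{Re}\zeta,\operatorname{Im}\zeta)$. Each term of $\partial^k\operatorname{Tr}G$ is one entry of $G^2$ times $k-1$ entries of $G$, all with indices in $\{i,n+j\}$. By (18), $|\partial^kf_z(\eta_2)|\le C\Lambda_{ij}^k$. Where $\mathcal Z\le1$, Hölder's inequality then gives
$$|\partial^k\mathcal Z|\le C\Lambda_{ij}^k\sum_{z\in\mathcal D}(2f_z(\eta_2))^{p-3}\le Cn^{6/p}\Lambda_{ij}^k.$$
Therefore $|\partial^kF|\le Cn^\delta\Lambda_{ij}^k$ for $|\zeta|\le n^{-1/4}$.

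Expand $F$ to second order at $\zeta=0$. The first two moments of $x_{ij}$ and $y_{ij}$ agree, and values above $n^{-1/4}$ are negligible by (A2). This step thus changes $\mathbb EF$ by at most $Cn^{-3/2+\delta}\Lambda_{ij}^3+n^{-10}$. Summing over all positions,
$$|\mathbb EF(X)-\mathbb EF(Y)|\le Cn^{-1/4+52\delta}\to0.$$

Taking $\Phi=1$ and using (17), we get $\mathbb E\chi(\mathcal Z(X))\to1$. The cutoff can therefore be removed on both sides. So the total variation distance between the laws of $(\mathcal N_X(\Omega_j))_j$ and $(\mathcal N_Y(\Omega_j))_j$ tends to zero. Theorem 2 for $Y$, proved in Section 5, completes the proof. ∎

## 8. Proof of Theorem 1

By (I2), we may intersect all regions with $\{u\le\frac12n^{-1/2+\delta}\}$. The $\ell$-neighborhood of this outer circle has negligible $\mu$-mass.

**Parts (a) and (b).** Write
$$z=\Big(1+\sqrt{\frac\gamma{4N}}+\frac x{\sqrt{4N\gamma}}\Big)e^{i\theta}.$$
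For $z\in\mathcal W$ with $x\ge x_0$, we have $u=(\gamma+x)/\sqrt{N\gamma}+O(n^{-1+2\delta})$. Since $e^{-\gamma/2}=\sqrt{2\pi/N}\,\log N$, it follows uniformly that
$$\mu(dz)=(1+o(1))\,\frac{e^{-x-x^2/(2\gamma)}}{1+x/\gamma}\,\frac{dx\,d\theta}{2\pi}.$$
This converges to $e^{-x}dx\,d\theta/2\pi$, with an integrable majorant.

Moving $z$ by $\ell$ changes $x$ by $O((\log n)^{-1/2})$ and $\theta$ by $o(1)$. So Theorem 2 applies to any finite family of disjoint rectangles in $(x,\theta)$ that are bounded below in $x$. For $\beta=1$ we symmetrize the rectangles under conjugation. Applying Theorem 2 to shrinking sectors around the real axis also shows that, with probability $1-o(1)$, no eigenvalue with $x\ge x_0$ is real. This proves (b). Part (a) is the probability that the region above level $x$ contains no eigenvalue.

**Part (c).** Write
$$z=1+\sqrt{\frac{\gamma'}{4N}}+\frac x{\sqrt{4N\gamma'}}+\frac{iy}{(N\gamma')^{1/4}},\qquad x'=x+y^2.$$
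For $z\in\mathcal W$ with $x\ge x_0$, we have $u=(\gamma'+x')/\sqrt{N\gamma'}+O(n^{-1+2\delta})$. The definition of $\gamma'$ gives
$$\mu(dz)=(1+o(1))\,\frac{e^{-x'-x'^2/(2\gamma')}}{1+x'/\gamma'}\,\frac{dx\,dy}{\sqrt\pi}.$$
The truncated half-plane $\{x>x_0\}$ therefore has $\mu$-mass tending to $e^{-x_0}$, and the $\ell$-neighborhood of its boundary has mass $o(1)$. By Theorem 2, the probability that it contains no eigenvalue tends to $\exp(-\frac\beta2e^{-x_0})$. ∎

## References

[1] J. Alt, L. Erdős, T. Krüger, *Spectral radius of random matrices with independent entries*, Probab. Math. Phys. 2 (2021), 221–280. arXiv:1907.13631.

[2] A. Bandeira, M. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023). arXiv:2108.06312.

[3] S. Chatterjee, *A generalization of the Lindeberg principle*, Ann. Probab. 34 (2006).

[4] G. Cipolloni, L. Erdős, D. Schröder, *Edge universality for non-Hermitian random matrices*, Probab. Theory Related Fields 179 (2021).

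[5] G. Cipolloni, L. Erdős, D. Schröder, Y. Xu, *Directional extremal statistics for Ginibre eigenvalues*, J. Math. Phys. 63 (2022), 103303; and *On the rightmost eigenvalue of non-Hermitian random matrices*, Ann. Probab. 51 (2023), 2192–2242.

[6] G. Cipolloni, L. Erdős, Y. Xu, *Precise asymptotics for the spectral radius of a large random matrix*, J. Math. Phys. 65 (2024), 063302.

[7] G. Cipolloni, L. Erdős, Y. Xu, *Universality of extremal eigenvalues of large random matrices*, arXiv:2312.08325.

[8] A. Edelman, E. Kostlan, M. Shub, *How many eigenvalues of a random matrix are real?*, J. Amer. Math. Soc. 7 (1994); and A. Edelman, *The probability that a random real Gaussian matrix has k real eigenvalues, related distributions, and the circular law*, J. Multivariate Anal. 60 (1997).

[9] W. Hachem, M. Louvaris, *On the spectral radius and the characteristic polynomial of a random matrix with independent elements and a variance profile*, arXiv:2501.03657.

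[10] Y. Han, *Spectral radius concentration for inhomogeneous random matrices with independent entries*, arXiv:2501.01079.

[11] D.-Z. Liu, L. Zhang, *Phase transition of eigenvalues in deformed Ginibre ensembles*, arXiv:2204.13171.

[12] A. Maltsev, M. Osman, *Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries*, arXiv:2310.11429; and M. Osman, *Bulk universality for real matrices with independent and identically distributed entries*, arXiv:2402.04071.

[13] B. Rider, *A limit theorem at the edge of a non-Hermitian random matrix ensemble*, J. Phys. A 36 (2003).

[14] B. Rider, C. Sinclair, *Extremal laws for the real Ginibre ensemble*, Ann. Appl. Probab. 24 (2014), 1621–1651.
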